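# The Mumford conjecture for surfaces of infinite genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the continuous rational cohomology of the pure mapping class group of every orientable surface whose ends are all accumulated by genus. We also compute the homology, as discrete groups, of the mapping class groups of the Cantor tree and the blooming Cantor tree.

In [MW] Madsen and Weiss proved Mumford's conjecture that the rational cohomology of the mapping class group of a compact surface of large genus is polynomial on the classes $\kappa_1,\kappa_2,\dots$. No counterpart has been known when the genus is actually infinite, and computing the homology of these groups is one of the problems raised in [AV]. Aramayona, Patel and Vlamis [APV] found the first integral cohomology of the pure mapping class group. Beyond this there are two obstacles. Palmer and Wu [PW3] showed that the homology classes dual to the $\kappa_i$ die in infinite genus. Moreover the homology of the discrete group is often uncountable [D, PW2], and Domat's classes in degree one are detected by discontinuous homomorphisms. One should therefore take the topology of the group into account.

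In this note we supply the missing counterpart. Let $S$ be a connected noncompact orientable surface with compact boundary and no planar ends. Let $V$ be the space of locally constant rational functions on its space of ends, modulo constants. We show that the continuous cohomology of the pure mapping class group is the exterior algebra
$$H^*_c(\mathrm{PMap}(S);\mathbb Q)\cong\Lambda\big(V\tau_0\oplus V\tau_1\oplus V\tau_2\oplus\cdots\big),\qquad \deg\tau_i=2i+1,$$
and that it injects into the cohomology of the discrete group. For finitely many ends we obtain the answer with arbitrary coefficients. To our knowledge only the summand $V\tau_0$, from [APV], was known.

We do not determine the discontinuous classes in general, but in two basic cases we find all the homology of the discrete group. The full mapping class group of the blooming Cantor tree is acyclic, and that of the sphere minus a Cantor set has the homology of $BSO(3)$. Palmer and Wu [PW1] treated these surfaces with a disk or a point removed, and $H_2$ of the second group was found in [CC].

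The method comes from the erratum [HVW] of Hatcher, Vogtmann and Wahl. They prove independence of the number of boundary components for automorphisms of free groups by working in a direct limit. There the relevant complex is contractible, its stabilizers are copies of the whole group, and an argument of Ivanov [I] makes the coefficient systems constant. A surface of infinite genus is already such a limit, and their argument will show that removing a compact piece does not change the cohomology of its mapping class group. This lets us pass to a second limit, over smaller and smaller open subgroups, in which continuous cohomology disappears. What remains is the cohomology of a category of compact surfaces, to which [MW] applies.

All surfaces are oriented and have compact boundary, which homeomorphisms fix pointwise. We use without comment the classification of noncompact surfaces [R] and the standard facts about isotopies of arcs and subsurfaces. For connected $S$, write $G(S)=\mathrm{PMap}(S)$ for the group of mapping classes fixing every end. For a finite disjoint union, $G(S)$ is the product of the groups of the components. The subgroups $G(S-K)$ supported off compact subsurfaces $K$ form a basis of neighborhoods of the identity. It suffices to use those $K$ for which each component of $S-K$ is noncompact and has one boundary circle.

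For an abelian group $A$, the continuous cohomology $H^*_c(G;A)$ is computed from $G$-invariant locally constant functions $G^{q+1}\to A$. We need two of its properties.

(a) *Every class of positive degree vanishes on some $G(S-K)$.* A cocycle is constant on $U^{q+1}$ for a small open subgroup $U$, and constant cocycles of positive degree are coboundaries.

(b) *If $G$ acts on an acyclic semi-simplicial set $X$ with open stabilizers, there is a spectral sequence*
$$E_1^{p,q}=\prod_{\sigma\in X_p/G}H^q_c(G_\sigma;A)\ \Rightarrow\ H^{p+q}_c(G;A).$$
This comes from the double complex of invariant locally constant functions on $G^{q+1}\times X_p$. For fixed $q$ it is the cochain complex of $X$ with coefficients in the locally constant functions on $G^q$. For fixed $p$ it computes the cohomology of the stabilizers, since there is a continuous $G_\sigma$-equivariant retraction $G\to G_\sigma$. The same spectral sequence exists for the discrete group.

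Fix points $b_0,b_1$ in the boundary of a connected surface $F$. A $p$-simplex of $Z(F)$ is an isotopy class of systems of $p+1$ arcs from $b_0$ to $b_1$, disjoint except at their endpoints, with connected complement, and with the same anticlockwise order at $b_0$ as at $b_1$. Harr, Vistrup and Wahl [HaVW] proved that $Z(F)$ is at least $(2g-4)/3$-connected when $F$ is compact of genus $g$. By exhaustion, $Z(F)$ is contractible when $F$ has infinite genus.

**Stability Lemma.** *Let every component of $S$ have infinite genus, and let $S'$ be obtained by gluing a compact surface to one component, without creating new components. Then $G(S)\to G(S')$ induces isomorphisms on $H^*_c$ and on $H^*$ with any coefficients $A$. The same holds for full mapping class groups.*

*Proof.* The argument is the same for both topologies and both kinds of group. Suppose first that $S$ is obtained from $S'$ by cutting along a nonseparating arc. We treat all such pairs at once, by induction on the degree $k$.

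Let $G=G(S')$ act on the complex $Z$ of the component being cut, with $b_0,b_1$ the endpoints of the arc. By the classification of surfaces the action is transitive on $p$-simplices. The stabilizer of $\sigma$ is the group of the surface cut along $\sigma$, which again has infinite genus.

For $q<k$, induction shows that $H^q_c(G)\to H^q_c(G_\sigma)$ is an isomorphism for all $\sigma$. Inner automorphisms act trivially on $H^q_c(G)$, so these isomorphisms turn every coface map in row $q$ of (b) into the identity. Thus $E_2^{p,q}=0$ for $p>0$ and $q<k$, and
$$H^k_c(G)=\ker\big(d_1\colon E_1^{0,k}\to E_1^{1,k}\big).$$
For an edge $(a_0,a_1)$, a Dehn twist along the closed curve $a_0\cup a_1$, pushed into the interior, carries $a_0$ to $a_1$. It commutes with the stabilizer of the edge. So the two cofaces agree and $d_1=0$, which completes the induction.

This deals with attaching a 1-handle. Capping off a boundary circle, when the component has another one, is left inverse to attaching a 1-handle, so it too gives an isomorphism. The lemma follows whenever the enlarged component has nonempty boundary.

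If it has empty boundary, use instead the semi-simplicial set of isotopy classes of embeddings of $p+1$ ordered disjoint one-holed tori. Any finite part of it can be coned off by a torus lying outside a large compact set, so it is contractible. The action is again transitive on $p$-simplices. Each stabilizer is the group of the complement of the tori, and the case already proved applies to inclusions between stabilizers.

We repeat the induction, with a new reason for $d_1=0$. The two cofaces differ by conjugation by an element exchanging two tori. This can be supported in a compact subsurface $N$ which contains them and does not separate. The cofaces therefore agree after restriction to $G(S'-N)$, and this restriction is an isomorphism. Hence removing a torus from $S'$ does not change the cohomology. Choosing the torus inside $S$ reduces the lemma to the previous case. ∎

Combining the lemma with (a) gives a vanishing statement:

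(c) *If each component of $S$ has one end and infinite genus, then $H^q_c(G(S);A)=0$ for $q>0$.*

To handle several ends we cut them apart. Let $W$ be a connected surface of infinite genus with nonempty boundary. Let $\mathcal D_h(W)$ be the poset, under inclusion, of isotopy classes of compact connected subsurfaces $D$ of genus at least $h$ which contain $\partial W$ and have exactly one other boundary circle. For $h\le 0$ there is no condition on the genus.

**Acyclicity Lemma.** *The poset $\mathcal D_h(W)$ is acyclic.*

*Proof.* These posets are nonempty. Assume that their reduced homology vanishes below degree $k$, for all $W$ and $h$. We prove vanishing in degree $k$ by induction on $2h+b$, where $h\geq0$ and $b$ is the number of boundary circles of $W$. If $h=0$ and $b=1$, a collar of $\partial W$ is a least element.

Otherwise take $h'\gg h,k$. The elements of $\mathcal D_{h'}(W)$ containing a given $D\in\mathcal D_h(W)$ form the poset $\mathcal D_{h'-g(D)}(W-D)$. By Quillen's fiber lemma, the map $\tilde H_k(\mathcal D_{h'}(W))\to\tilde H_k(\mathcal D_h(W))$ is onto.

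Choose $b_0,b_1$ on different boundary circles if $b>1$. For a simplex $\sigma$ of $Z(W)$, let $\mathcal D^\sigma\subset\mathcal D_{h'}(W)$ consist of the subsurfaces containing $\sigma$. This is one of our posets for the surface $W$ cut along $\sigma$. Consider the double complex
$$\bigoplus_{\sigma\in Z(W)_p}C_q(\mathcal D^\sigma).$$
A chain with least element $D$ occurs exactly for the simplices of $Z(D)$, which is highly connected since $h'$ is large. So the total homology is that of $\mathcal D_{h'}(W)$ through degree $k$. On the other hand $Z(W)$ is contractible, and each $\mathcal D^\sigma$ is acyclic below degree $k$. It follows that $\tilde H_k(\mathcal D_{h'}(W))$ is generated by the images of the groups $\tilde H_k(\mathcal D^a)$, where $a$ runs over the vertices of $Z(W)$.

Let $W_a$ be $W$ cut along $a$. If $b>1$, the inclusion $\mathcal D^a\to\mathcal D_h(W)$ factors through $\mathcal D_h(W_a)$, and $W_a$ has $b-1$ boundary circles. If $b=1$, it factors through $\mathcal D_{h-1}(W_a)$, and $W_a$ has two boundary circles. In both cases $2h+b$ has dropped, so all these images vanish in $\tilde H_k(\mathcal D_h(W))$. ∎

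Now let $S$ be connected and noncompact, with nonempty boundary and no planar ends. Let $P=\{E_1,\dots,E_n\}$ be a partition of its space of ends $E$ into nonempty clopen sets. By a *neighborhood* of $E_j$ we mean a closed connected subsurface of the interior of $S$ with one boundary circle and with space of ends $E_j$. Let $\mathcal K_P$ be the poset of isotopy classes of compact subsurfaces $K$ obtained by removing disjoint neighborhoods $S_1,\dots,S_n$ of $E_1,\dots,E_n$.

This poset is acyclic. To see this, first consider the poset of neighborhoods of a single clopen set $E'$. Any finite part of it lies in a connected subsurface $W$ containing $\partial S$ whose space of ends is exactly $E'$. That part therefore comes from $\mathcal D_0(W)$, and the poset is acyclic by the lemma.

Next consider the map $(S_1,\dots,S_j)\mapsto(S_1,\dots,S_{j-1})$ on tuples of disjoint neighborhoods. The preimage of the tuples containing a given one retracts, by shrinking the first $j-1$ entries, onto the poset of neighborhoods of $E_j$ in $S-(S_1\cup\dots\cup S_{j-1})$. The fiber lemma and induction on $j$ finish the argument.

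We want an action whose stabilizers are supported off $K$, so we parametrize the subsurfaces. Let $K_g$ be a standard surface of genus $g\geq0$ whose boundary consists of $\partial S$ and $n$ numbered circles. Consider the isotopy classes rel $\partial S$ of orientation-preserving embeddings $K_g\to S$ with image in $\mathcal K_P$, the $j$-th circle bounding $S_j$. Preorder them by inclusion of images, and let $X$ be the nerve. The preorder is equivalent to $\mathcal K_P$, so $X$ is acyclic.

The group $G=G(S)$ acts transitively on the embeddings of each $K_g$. The stabilizer of a chain is $G(S-K)$, where $K$ is its largest member. The quotient $X/G$ is the nerve of a category $\mathcal O$ with objects the $K_g$. Its morphisms are the isotopy classes of embeddings $K_g\to K_{g'}$ rel $\partial S$ whose complement consists of $n$ connected cobordisms, each joining the two $j$-th circles for one $j$. Thus (b) becomes
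$$E_2^{p,q}=H^p\big(\mathcal O;H^q_c(G(S-K))\big)\ \Rightarrow\ H^{p+q}_c(G).\tag{1}$$
By the Stability Lemma every morphism of $\mathcal O$ acts on the coefficients by an isomorphism. If $S$ has $n$ ends and $P$ separates them all, then (c) gives
$$H^*_c(G;A)\cong H^*(\mathcal O;A).\tag{2}$$
In particular $\mathcal O$ is acyclic when $n=1$, by (c) again.

We now identify $\mathcal O$ for general $n$. Let $\Gamma_{g,r}$ be the mapping class group of the compact surface of genus $g$ with $r$ boundary circles. Gluing makes $M=\coprod_{g\ge0}B\Gamma_{g,2}$ a monoid, and $M^n$ acts on $N=\coprod_g B\mathrm{Map}(K_g)$.

The homotopy orbit space $N/\!/M^n$ is the classifying space of a 2-category. A 1-morphism $K\to K'$ consists of $n$ cobordisms and a mapping class from the glued surface to $K'$. The 2-morphisms are the mapping classes of the cobordisms. These act freely, since they inject into $\mathrm{Map}(K')$, and their orbits are the morphisms of $\mathcal O$. So $N/\!/M^n\simeq B\mathcal O$.

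The quotient $N/\!/M$ by the last factor alone is the case $n=1$ of this construction, with $n-1$ extra circles added to $\partial S$. It is therefore acyclic, and we obtain a homology equivalence
$$B\mathcal O\simeq(N/\!/M)/\!/M^{n-1}\longrightarrow(BM)^{n-1}.\tag{3}$$
By [T, MW, GMTW] the Pontryagin–Thom map $BM\to\Omega^{\infty-1}MTSO(2)$ is a weak equivalence. Both spaces are connected, and on loop spaces it is the Madsen–Weiss equivalence $\mathbb Z\times B\Gamma_\infty^+\to\Omega^\infty MTSO(2)$. Thus $H^*(BM;\mathbb Q)$ is an exterior algebra with one generator in each odd degree.

These generators have a concrete description in terms of Kawazumi's twisted Morita–Mumford classes [K]. For the moment we allow $\partial S$ to be empty, and we use rational coefficients. Marking a point of $S$ gives an extension $\pi_1S\to G_*\to G$, which models the universal bundle with fiber $S$. Let $e\in H^2(G_*)$ be the vertical Euler class. The fiber has no cohomology above degree one, so there is an edge homomorphism
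$$\epsilon\colon H^{m}(G_*)\to H^{m-1}(G;H^1(S)).$$

For a clopen set $E'\subset E$, the boundary of a neighborhood of $E'$ is a $G$-invariant class in $H_1(S)$. Extending linearly gives an invariant class $c_f$ for each locally constant $f\colon E\to\mathbb Q$. Put
$$\tau_i(f)=\langle\epsilon(e^{i+1}),c_f\rangle\in H^{2i+1}(G),\qquad i\ge0.$$
By Poincaré duality in the fiber this is, up to sign, the fiber integral of $e^{i+1}\cup d\phi$. Here $\phi$ is any function on the total space which equals $f$ near the ends and vanishes near the boundary. If $f$ is constant then $c_f$ is supported on $\partial S$, where the bundle is trivial, so $\tau_i(f)=0$.

For disconnected $S$ we add the classes of the components. Let $V(S)$ be the space of locally constant functions on $E$, modulo those constant on the ends of each component. Let $\Lambda(S)$ be the exterior algebra on $\bigoplus_{i\geq0} V(S)\tau_i$. We have defined a map $\Lambda(S)\to H^*(G(S))$. By naturality of $\epsilon$, the class $\tau_i(f)$ restricts on $G(S-K)$ to the class $\tau_i(f)$ of the surface $S-K$.

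**Independence Lemma.** *The map $\Lambda(S)\to H^*(G(S);\mathbb Q)$ is injective.*

*Proof.* We may assume $S$ is connected. Take a strip $\mathbb R\times[0,1]$, and at each integer replace a small disk by a one-holed surface $\Sigma$ of genus $g$. Any finite number of such strips can be properly and disjointly embedded in $S$, running from a fixed end $x$ to prescribed ends $y_s$. To see this, draw disjoint plain strips in $S$ and note that adding handles along them changes neither the homeomorphism type nor the ends.

On each strip $\mathrm{Diff}_\partial(\Sigma)$ acts on all the copies of $\Sigma$ at once. It commutes with the unit shift, tapered to the identity at the edges of the strip. This gives a bundle with fiber $S$ over $\prod_s(B\Gamma_{g,1}\times S^1)$.

Outside the copies of $\Sigma$ there is a nowhere zero vertical vector field, parallel to the strips. Hence $e$ is a sum of classes with disjoint supports, one for each strip. The copies of $\Sigma$ in strip $s$ sweep out the product of the universal $\Sigma$-bundle with $\mathbb R$, and along $\mathbb R$ the function $\phi$ runs from $f(x)$ to $f(y_s)$. Consequently $\tau_i(f)$ pulls back to
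$$\pm\sum_s\big(f(y_s)-f(x)\big)\,\kappa_i^{(s)}z_s,$$
where $z_s$ generates $H^1$ of the $s$-th circle and $\kappa_0=-2g$.

A nonzero element of $\Lambda(S)$ is a combination of monomials in the classes $\tau_i(1_{E_j})$ with $j<n$, for some partition $P$. Choose a monomial $\prod_s\tau_{i_s}(1_{E_{j_s}})$ which occurs in it, and take $x\in E_n$ and $y_s\in E_{j_s}$. For $g$ large there are classes $\beta_s\in H_{2i_s}(\Gamma_{g,1})$ on which $\kappa_{i_s}$ is nonzero. Since $z_s^2=0$, the chosen monomial is the only one which evaluates nontrivially on $\prod_s(\beta_s\times[S^1])$. ∎

Return to connected $S$ with nonempty boundary, and let $V_P\subset V(S)$ be spanned by the functions $1_{E_j}$. The construction of $\tau_i(1_{E_j})$ also makes sense on $\mathcal O$. Marking a point in each $K_g$ gives a cofibered category over $\mathcal O$ with fibers $\pi_1K_g$, carrying an Euler class. The class of the $j$-th circle in $H_1(K_g)$ is preserved by all morphisms. So the same formula defines a class in $H^{2i+1}(\mathcal O)$.

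Over the homotopy orbit space $X/\!/G$, the embeddings $K_g\to S$ map this family of surfaces to the universal $S$-bundle. They preserve Euler classes and send the $j$-th circle to $c_{1_{E_j}}$, with suitable orientations. Hence the composite
$$H^*(\mathcal O)\xrightarrow{\ \pi^*\ }H^*_c(G)\longrightarrow H^*(G),$$
where $\pi^*$ is the edge map of (1), sends the new class to $\tau_i(1_{E_j})$.

By the Independence Lemma the new classes with $j<n$ generate a free exterior algebra. By (3) this algebra has the same dimension as $H^*(\mathcal O)$ in each degree. We conclude:

(d) *The composite above maps $H^*(\mathcal O;\mathbb Q)$ isomorphically onto the subalgebra $\Lambda(\bigoplus_iV_P\tau_i)$ of $H^*(G;\mathbb Q)$.*

As $P$ is arbitrary, every $\tau_i(f)$ lifts to continuous cohomology. For disconnected $S$ we take the products of the complexes $X$ and of the categories $\mathcal O$, and then (1) and (d) continue to hold.

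**Theorem.** *Let $S$ be a connected noncompact orientable surface with compact boundary and no planar ends. Then*
$$H^*_c(\mathrm{PMap}(S);\mathbb Q)\longrightarrow H^*(\mathrm{PMap}(S);\mathbb Q)$$
*is injective, with image the exterior algebra $\Lambda(S)$. If $S$ has a finite number $n$ of ends, then for every abelian group $A$,*
$$H^*_c(\mathrm{PMap}(S);A)\cong H^*\big((\Omega^{\infty-1}MTSO(2))^{n-1};A\big).$$

Thus the Loch Ness monster surface has no continuous cohomology in positive degrees, while the two-ended ladder has one rational generator in each odd degree. For discrete groups we have:

**Corollary.** *The full mapping class group of the blooming Cantor tree, the boundaryless surface with a Cantor set of ends all accumulated by genus, is acyclic.*

Indeed, this group is acyclic after an open disk is removed from the surface [PW1]. By the Stability Lemma, replacing the disk does not change its cohomology with any coefficients.

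*Proof of the theorem.* By the Stability Lemma we may remove a disk and assume $\partial S\neq\emptyset$. The second statement then follows from (2) and (3).

We prove the first by induction on the degree $k$, for all finite disjoint unions of such surfaces with nonempty boundary. The case $k=0$ is clear, and we already know that the image contains $\Lambda(S)$.

Let $x\in H^k_c(G)$ with $k>0$. By (a) there are a partition $P$ and $K\in\mathcal K_P$ such that $x$ vanishes on $G(S-K)$. The category $\mathcal O$ is connected, and its morphisms act on the coefficients of (1) by isomorphisms. So $x$ vanishes on the stabilizers of all vertices of $X$, and it has positive filtration in (1).

The kernel of the surjection $V(S)\to V(S-K)$ is $V_P$. Choose a basis for a complement of $V_P$, and choose continuous lifts of the classes $\tau_i(f)$ for $f$ in this basis. Let $t$ run over the monomials in these lifts.

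By induction, the monomials of degree $q<k$ restrict to a basis of $H^q_c(G(S-K))$, for every $K\in\mathcal K_P$. They therefore trivialize the coefficient system in row $q$. Since $\mathcal O$ has finite-dimensional homology in each degree,
$$E_2^{p,q}=\bigoplus_{\deg t=q}H^p(\mathcal O)\cdot t\qquad(q<k).$$
Each element of this group is represented by a sum of global classes $\pi^*(b)\cup t$. Subtracting such sums from $x$, one filtration step at a time, gives
$$x=\sum_t\pi^*(b_t)\cup t.$$

By (d) the image of $x$ in $H^k(G)$ lies in $\Lambda(S)$. Furthermore $\Lambda(S)$ is a free module over $\Lambda(\bigoplus_iV_P\tau_i)$ with basis the images of the monomials $t$. If the image of $x$ is zero, the Independence Lemma and (d) force every $b_t$ to vanish, so $x=0$. ∎

The passage to a category of compact surfaces also settles the case of a planar Cantor set of ends.

**Proposition.** *If $F$ is a closed connected oriented surface and $C\subset F$ is a Cantor set, then*
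$$H_*(\mathrm{Map}(F-C);\mathbb Z)\cong H_*(B\mathrm{Diff}^+(F);\mathbb Z).$$
*For $F=S^2$ this is the homology of $BSO(3)$.*

*Proof.* Let $F_m$ be $F$ minus $m\ge3$ open disks. Consider the isotopy classes of orientation-preserving embeddings $F_m\to F-C$ whose complementary components in $F$ are disks that each meet $C$. Preorder them by inclusion of images. Any two systems of disks covering $C$ have a common refinement, so the nerve is contractible.

The stabilizers are products of mapping class groups of a disk minus a Cantor set, which are acyclic by [PW1]. Thus $\mathrm{Map}(F-C)$ has the homology of the quotient, which is the nerve of a category $\mathcal O'$. The objects of $\mathcal O'$ are the $F_m$. Its morphisms are the isotopy classes of embeddings obtained by gluing a disk with at least one hole to each boundary circle.

Let $Y_p$ be the space of chains $D_0\supset\dots\supset D_p$, where each $D_i$ is a union of at least three disjoint smooth closed disks in $F$, and $D_{i+1}$ lies in the interior of $D_i$ and meets all its components. By the theorems of Smale and Earle–Schatz [ES], the stabilizer in $\mathrm{Diff}^+(F)$ of a chain has contractible components. Its group of components is the automorphism group of the corresponding string of $p$ arrows in $\mathcal O'$. So $Y_p/\!/\mathrm{Diff}^+(F)$ is the classifying space of the groupoid of such strings, and $|Y_\bullet|/\!/\mathrm{Diff}^+(F)\simeq B\mathcal O'$. It remains to show that $|Y_\bullet|$ is weakly contractible.

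Let $Y'_p$ consist of a chain together with a finite subset of the interior of $D_p$ meeting every component. The space of nonempty finite subsets of a connected manifold is weakly contractible [L, Theorem 5.5.1.6]. Hence the bundle $Y'_p\to Y_p$ is a weak equivalence.

Now forget the chain, mapping to the space $R$ of finite subsets of $F$ with at least three points. This makes $Y'_\bullet$ an augmented topological flag complex over $R$. The map $Y_0'\to R$ is surjective and has local sections through every point. Any finitely many vertices over one set $T$ are joined to a common vertex, given by small disks around the points of $T$. These conditions imply that $|Y'_\bullet|\to R$ is a weak equivalence [GR, Theorem 6.2].

Finally, let $f$ map a sphere to $R$ and fix $T_0\in R$. Since $f$ is homotopic to the constant map $T_0$ through nonempty finite subsets, we have
$$f=f\cup f\simeq f\cup T_0\simeq T_0\cup T_0=T_0$$
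within $R$. Thus $R$ is weakly contractible. ∎
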